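\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\sq}{\operatorname{sq}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mn}{\medskip\noindent}

\begin{document}

\title[The ordering threshold for colorings]{The exact ordering threshold for colorings of the Hamming cube and of $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all large $d$ we determine exactly which numbers $q$ of colors give long-range order in random proper colorings of the Hamming cube $Q_d$ and of the lattice $\Z^d$. Order occurs if and only if $q$ is less than the degree: $q\le d-1$ for the cube and $q\le 2d-1$ for the lattice. The proof combines an Euler characteristic identity for Kempe chains with entropy and reflection positivity.
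\end{abstract}

\maketitle

\section{Introduction}

\subsection{Theorems and background}

Let $f$ be a uniformly random $q$-coloring of the Hamming cube $Q_d$, and put $N=2^d$. (All colorings are proper, and $q\ge2$. Other definitions are in Section~\ref{Defs}.) A \emph{Kempe chain} of $f$ is a component of the subgraph induced by two color classes. Fix a vertex $y$, choose a color $b\ne f_y$ uniformly, and let $K$ be the chain through $y$ with colors $f_y$ and $b$. Set $\chi=\E|K|$.

Our first result locates the ordering transition to the last color.

\begin{thm}\label{cube}
There are constants $c,C>0$ such that, for all large $d$,
\[
\chi\ge cN/d^3\quad\text{if } q\le d-1,
\qquad\qquad
\chi\le Cd^2\quad\text{if } q\ge d.
\]
\end{thm}

\noindent
The quantity $\chi$ is the susceptibility of the model. If $n_a^+$ and $n_a^-$ count the even and odd vertices of color $a$, then (by Lemma~\ref{kempe})
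\[
\E\sum_a(n_a^+-n_a^-)^2=(1-1/q)N\chi .
\]
So with $d-1$ colors the two sides of the cube have color distributions that differ on the scale $N$, and with $d$ colors they differ only on the scale $\sqrt N$, up to powers of $\log N$ in both cases.

The lattice has the same threshold in terms of its degree.

\begin{thm}\label{lattice}
For all large $d$ the following hold for $q$-colorings of $\Z^d$.
\begin{enumerate}
\item[(a)] If $q\le 2d-1$, then there is a periodic Gibbs measure of maximal entropy in which some color is more frequent on even vertices than on odd ones. In particular there is more than one such measure.
\item[(b)] If $q\ge 2d$, then every periodic Gibbs measure of maximal entropy is invariant under all permutations of the colors and has no infinite Kempe chain.
\end{enumerate}
\end{thm}

\noindent
Part (b) holds for every $d\ge2$.

\mn
\emph{Some background}

\mn
For fixed $q$, Engbers and Galvin \cite{EG} showed that nearly every coloring of $Q_d$ has a \emph{main phase}: a splitting of the colors into two nearly equal parts, one for each side of the cube, that is respected at almost all vertices. This is the starting point for the asymptotic count of 4-colorings by Kahn and Park \cite{KP}, which followed Galvin's count for $q=3$ \cite{G}. Jenssen and Keevash \cite{JK} then treated every fixed $q$.

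On $\Z^d$ with $d$ large, order for $q=3$ was proved by Peled \cite{Pel} and by Galvin, Kahn, Randall and Sorkin \cite{GKRS}. The general result is due to Peled and Spinka \cite{PS}, and is the closest predecessor of Theorem~\ref{lattice}.

\begin{thm}[\cite{PS}]
If $q\ge3$ and $d\ge Cq^{10}\log^2q$, then each splitting of the colors into parts of sizes $\lfloor q/2\rfloor$ and $\lceil q/2\rceil$ gives rise to ordered Gibbs measures of maximal entropy on $\Z^d$.
\end{thm}

\noindent
In the other direction, the Gibbs measure is unique for $q>4d$ (Koteck\'y; see \cite{SS}) and even for $q>3.53d$ \cite{GMP}. It was shown recently that Glauber dynamics mixes rapidly on graphs of large maximum degree $\Delta$ once $q\ge(1+\delta)\Delta$ \cite{Mix}.

Salas and Sokal \cite{SS} proposed that each lattice has a critical number of colors $q_c$. Koteck\'y, Sokal and Swart \cite{KSS} suggested that $q_c(\Z^d)\approx2d$. Peled and Spinka \cite[Sec.\ 1.2]{PS} asked whether a threshold in $q$ exists at all, and whether it grows linearly with $d$. Theorem~\ref{lattice} says that, for the breaking of color symmetry in high dimension, there is a threshold and it lies between $2d-1$ and $2d$. For the hard-core model the analogous threshold is known asymptotically \cite{HP,Act}.

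\mn
\emph{Meaning and plan}

\mn
On the $\Delta$-regular tree, a Kempe chain is a branching process with mean $(\Delta-1)/(q-1)$, which is supercritical exactly when $q<\Delta$ (compare \cite{BW}). The theorems say that this prediction is exactly right for the cube and the lattice. There is little room to spare. A heuristic calculation (Section~\ref{Orient}) puts the transition at $q=\Delta-\frac12$, so the correction caused by 4-cycles is as large as the distance to the nearest integer. The cases $q=\Delta-1$ and $q=\Delta$ are therefore the crux, and each is decided by an argument about 4-cycles.

Section~\ref{Setup} states three main lemmas and derives Theorem~\ref{lattice}(a) and the first half of Theorem~\ref{cube} from them. Section~\ref{Tools} collects tools, and Section~\ref{Proof} contains the remaining proofs. Section~\ref{More} records what is left open.

\section{Setting up}\label{Setup}

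\subsection{Definitions and conventions}\label{Defs}

Throughout, $\Gamma$ is $Q_d$ (identified with $\Z_2^d$) or $\Z^d$, and $\Delta\in\{d,2d\}$ is its degree. We put $\epsilon_x=1$ for even $x$ and $\epsilon_x=-1$ for odd $x$. Asymptotic notation refers to $d\to\infty$ unless we say otherwise.

A \emph{square} is a 4-cycle. For a finite subgraph $H$ of $\Gamma$, let $\sq(H)$ be its number of squares and $\cyc(H)$ the number of its edges outside a maximal spanning forest. Each square contains such an edge, and each edge lies in fewer than $\Delta$ squares, so
\begin{equation}\label{sqcyc}
\cyc(H)\ge\sq(H)/\Delta .
\end{equation}

A measure on colorings is \emph{Gibbs} if, given the colors outside any finite set, the coloring is uniform among those possible. On $Q_d$ this just means uniform. A measure is \emph{symmetric} if it is invariant under all automorphisms of $\Gamma$ and all permutations of the colors. On $\Z^d$, a measure is \emph{periodic} if it is invariant under a finite-index group of translations. It is \emph{maximal} if it is periodic and its entropy per vertex has the largest possible value, denoted $h^*$.

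Let $\mathbf v_1,\dots,\mathbf v_q\in\R^q$ be unit vectors with pairwise inner products $-\lambda$, where
\[
\lambda=1/(q-1).
\]
The \emph{spin} at $x$ is $\sigma_x=\epsilon_x\mathbf v_{f_x}$. For a symmetric measure, define $G$ and the probability measure $S$ by
\[
G(x-y)=\E\ip{\sigma_x}{\sigma_y},\qquad G(x)=\int e^{ik\cdot x}\,dS(k).
\]
Here $k$ ranges over $(\R/2\pi\Z)^d$ for the lattice and over $\{0,\pi\}^d$ for the cube. Since colorings are proper, $G(e_i)=\lambda$. The \emph{order parameter} is
\[
M=S(\{0\}),
\]
which is the mean value of $G$ over $\Gamma$.

The \emph{mirrors} of $Q_d$ are the hyperplanes $x_i=x_j$. Those of $\Z^d$ are the hyperplanes $x_i=n$ and $x_i\pm x_j=n$, with $n\in\Z$. No edge joins the two open sides of a mirror, and the associated reflection $\theta$ preserves parity. For a function $X$ of the coloring, write $\theta X(f)=X(f\circ\theta)$. We call a symmetric measure \emph{reflection positive} if, for every mirror,
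\begin{equation}\label{RP}
\E\ip X{\theta X}\ge0\qquad\text{whenever}\qquad X=\sum_xc_x\sigma_x+V,
\end{equation}
where the sum is finite and runs over one closed side, $c_x\in\R$, and $V$ is a bounded $\R^q$-valued function of the colors on the mirror.

\subsection{Main points}

The first lemma is behind both disorder statements.

\begin{lemma}\label{euler}
For a uniform $q$-coloring of a finite $\Delta$-regular bipartite graph, with $K$ and $\chi$ defined as in the introduction,
\[
(1-\Delta/q)\,\chi+\E\cyc(K)=1 .
\]
\end{lemma}

The second produces order.

\begin{lemma}\label{main}
There is a constant $c>0$ for which the following holds when $d$ is large. Suppose $q\le\Delta-1$, and let $\mu$ be a symmetric, reflection positive Gibbs measure on $q$-colorings of $\Gamma$ whose Kempe chains are a.s.\ finite. Then $M\ge c\Delta^{-3}$, and also
\begin{equation}\label{first}
M\ge\frac1{q-1}-\frac1{\Delta-2}-O(\Delta^{-3}).
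\end{equation}
\end{lemma}

\noindent
For $q=4$, the right side of \eqref{first} tends to $1/3$, which is the value of $M$ given by the six main phases of \cite{KP}.

The third lemma supplies a measure on the lattice to which the second applies. This is not automatic, because a torus cannot be cut in two along a diagonal mirror.

\begin{lemma}\label{exist}
For all $d,q\ge2$ there is a symmetric, reflection positive, maximal measure on $q$-colorings of $\Z^d$.
\end{lemma}

\begin{proof}[Proof of the first half of Theorem~\ref{cube}]
Given the colors on a mirror of $Q_d$, the colorings of its two sides are independent and, after reflection, identically distributed. So the uniform measure is reflection positive. (This reflection is familiar from Hatami's work on graph norms \cite{Hat}.) Lemma~\ref{kempe}(a) gives $\chi=\sum_xG(x)=NM$, and Lemma~\ref{main} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}(a)]
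Maximal measures are Gibbs (Section~\ref{Ent}). If the assertion fails, then by Lemma~\ref{align}(b) no maximal measure has an infinite Kempe chain. Take the measure from Lemma~\ref{exist}. By Lemma~\ref{kempe}(a), $G(x)\to0$ as $x\to\infty$, so $M=0$. This contradicts Lemma~\ref{main}.
\end{proof}

\section{Tools}\label{Tools}

\subsection{Kempe chains}

To \emph{switch} a chain is to exchange its two colors. A Gibbs measure is preserved by any measurable involution that changes only finitely many colors in each coloring, and so by switches of finite chains. Part (a) of the next lemma is the standard cluster representation of Wang, Swendsen and Koteck\'y \cite{WSK}; see also \cite{FS}.

\begin{lemma}\label{kempe}
Consider a Gibbs measure on colorings of a bipartite graph, with all chains a.s.\ finite. Let $y$ be even, define $K$ as in the introduction, and write $G_y(x)=\E\ip{\sigma_x}{\sigma_y}$. Then:
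\begin{enumerate}
\item[(a)] $\pr(x\in K)=G_y(x)$ for every vertex $x$;
\item[(b)] $\pr(u,v\in K)=(G_y(u)+G_y(v))/q$ for every edge $uv$;
\item[(c)] $\E[\one\{f_y=f_w\}\ip{\sigma_x}{\sigma_y}]\ge0$ for every even $w$ and every $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The average over $b$ of
\[
\epsilon_x(\one\{f_x=f_y\}-\one\{f_x=b\})
\]
is $\ip{\sigma_x}{\sigma_y}$. The displayed variable equals $1$ if $x\in K$. Otherwise it is either zero or changes sign when the chain of $x$ is switched. This gives (a). For (c), note that on $\{f_y=f_w\}$ the variable equals $1$ whenever the chain of $x$ contains $y$ or $w$, and that the remaining cases cancel as before.

For (b), let $u$ be the even end. The same switching shows that
\begin{align*}
\pr(u,v\in K)&=\pr(f_u=f_y,\ f_v=b)-\pr(f_u=b,\ f_v=f_y)\\
&=\frac{\pr(f_u=f_y)-\pr(f_v=f_y)}{q-1}.
\end{align*}
Now substitute $\pr(f_x=f_y)=(1+(q-1)\epsilon_xG_y(x))/q$.
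\end{proof}

\subsection{Molloy and Rosenfeld}

We need a crude bound on marginals. The proof is Rosenfeld's counting method \cite{Ros}, as applied to Molloy's theorem \cite{Mol} by Hurley and Pirot \cite{HuP} and by Martinsson \cite{Mar}. Put $C_0=10^5$.

\begin{lemma}\label{lists}
Let $\Delta$ be large, and let $H$ be a finite bipartite graph with degrees at most $\Delta$ and with color lists of size at least $\Delta/3$. In a uniform coloring of $H$ from these lists, any $j$ vertices receive prescribed colors with probability at most $(C_0/\Delta)^j$.
\end{lemma}

\begin{proof}
Let $Z(H)$ count the colorings. It is enough to show that $Z(H)\ge(\Delta/C_0)Z(H-v)$ for all $H$ and $v$, which we do by induction on $|V(H)|$.

Color $H-v$ uniformly. For a neighbor $u$ of $v$, let $L_u$ be the set of colors available at $u$ given the other colors. By induction,
\[
\pr(|L_u|=1)\le Z(H-v-u)/Z(H-v)\le C_0/\Delta .
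\]
So with probability at least $1/2$, at most $2C_0\le\Delta/6$ neighbors have $|L_u|=1$. Condition on the colors of the non-neighbors of $v$, and suppose that this event occurs. The neighbors are then colored independently.

After the forced colors are removed, $r\ge\Delta/6$ colors remain on the list of $v$. The probabilities that these colors are unused by the neighbors have product at least
\[
\prod_{u:\,|L_u|\ge2}(1-1/|L_u|)^{|L_u|}\ge4^{-\Delta}.
\]
Their sum is thus at least $r4^{-\Delta/r}\ge4^{-6}\Delta/6$. Hence $Z(H)/Z(H-v)$, which is the expected number of colors available at $v$, is at least $4^{-6}\Delta/12>\Delta/C_0$.
\end{proof}

When $q=\Delta-1$, the conclusion of the lemma holds for every Gibbs measure on $\Gamma$. For $\Z^d$, condition on the colors outside a large box; each vertex of the box loses at most $d$ colors.

\subsection{Entropy}\label{Ent}

We use the following standard facts (see \cite{Ru}). Entropy per vertex is affine and upper semicontinuous on the measures with a given group of periods. In particular, averaging a maximal measure over translations or symmetries gives a maximal measure. Maximal measures are Gibbs, by the Lanford--Ruelle theorem \cite[Ch.\ 4]{Ru}.

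For jointly stationary finite-valued processes $X,Y$ indexed by $\Z^{d-1}$, write $h(X)$ for entropy per site and $h(X\mid Y)=h(X,Y)-h(Y)$. The latter is also the limit over boxes $Q$ of $H(X_Q\mid Y)/|Q|$. So it obeys the chain rule, is subadditive in $X$, and decreases under further conditioning. Moreover $h(X\mid Y,Y')=h(X\mid Y)$ if $X$ and $Y'$ are conditionally independent given $Y$.

Let $\cM$ be the compact set of maximal measures on $\Z^d$ that are invariant under even translations. For $\mu\in\cM$ and a color $a$, put
\[
u_a(\mu)=\mu(f_0=a)-\mu(f_{e_1}=a).
\]
Let $u^*=\max_{\cM}u_a$, which does not depend on $a$. Since $\sum_au_a=0$, we have $u^*\ge0$.

\begin{lemma}\label{align}
\begin{enumerate}
\item[(a)] If $\mu\in\cM$ and $u_a(\mu)=u^*$, then a.s.\ every infinite chain that uses the color $a$ has it on its even vertices.
\item[(b)] If $u^*=0$, then every maximal measure has only finite chains and is invariant under permutations of the colors.
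\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $b\ne a$, and obtain $f'$ from $f$ by switching every infinite $\{a,b\}$-chain that has $a$ on its odd vertices. The restriction of $f$ to a box is determined by the restriction of $f'$ and the values of $f$ on the boundary of the box. So no entropy is lost, and the law of $f'$ is in $\cM$. If any chain is switched with positive probability, this law has a larger value of $u_a$, which is impossible.

(b) Now $u_a=0=u^*$ on all of $\cM$, for every $a$. By (a), an infinite $\{a,b\}$-chain would need both colors on its even vertices. So measures in $\cM$ have no infinite chains, and by averaging over translations neither does any maximal measure. Switching all $\{a,b\}$-chains that meet a given finite set now shows invariance under the exchange of $a$ and $b$.
\end{proof}

\subsection{Random walk}\label{Walk}

Let $\kappa$ be uniform on $\R/2\pi\Z$ (for the lattice) or on $\{0,\pi\}$ (for the cube). For $t\ge0$ put $\tau=t/d$ and
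\[
I(\tau)=\E e^{\tau\cos\kappa},\qquad J_n=\frac{\E[e^{\tau\cos\kappa}\cos n\kappa]}{I(\tau)},\qquad m=J_1,\qquad p(t)=e^{-t}I(\tau)^d.
\]
So $I$ is the Bessel function $I_0$ or $\cosh$, and
\[
e^{\tau\cos\kappa}/I(\tau)=\sum_nJ_ne^{in\kappa},
\]
with $n$ in $\Z$ or $\{0,1\}$. For a vector $x$ write $J_x=\prod_iJ_{x_i}$.

The map $t\mapsto m$ increases from $0$ to $1$, and we use $t$ and $m$ interchangeably as parameters. \emph{Primes always denote derivatives with respect to $m$.} For bounded $t$, the power series of the Bessel functions (or of $\tanh$) give
\begin{equation}\label{small}
m=(1+o(1))\,t/\Delta,\qquad\sum_{n\ge2}|J_n'|=O(t/\Delta).
\end{equation}

The function $p$ is the return probability of the continuous-time walk on $\Gamma$. It satisfies $dp/dt=-(1-m)p$, and its limit $p_\infty$ is $0$ or $2^{-d}$. For $d\ge3$ define
\begin{equation}\label{gdef}
g=\frac{\int_0^\infty t\,p\,(1-m)\,dt}{\int_0^\infty p\,(1-m)\,dt}
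=\frac{\int_0^\infty(p-p_\infty)\,dt}{1-p_\infty}.
\end{equation}

\begin{lemma}\label{walk}
We have $g=1+\Delta^{-1}+3\Delta^{-2}+O(\Delta^{-3})$ and
\[
\int_{\sqrt\Delta}^\infty(p-p_\infty)\,dt=O(e^{-\sqrt\Delta}).
\]
\end{lemma}

\begin{proof}
For $t\le\Delta$ we have $p(t)=\exp(-t+t^2/(2\Delta)-\delta)$ with $0\le\delta=O(t^4/\Delta^3)$. The range $t\ge\Delta$ contributes $e^{-\Omega(\Delta)}$ to the integral of $p-p_\infty$. For the cube this is because $p-p_\infty\le p(\Delta)e^{-2(t-\Delta)/d}$. For the lattice it is because $e^{-\tau}I(\tau)$ is decreasing and has an integrable cube. Both assertions follow, the first from
\[
\int_0^\infty e^{-t}\Big(1+\frac{t^2}{2\Delta}+\frac{t^4}{8\Delta^2}\Big)dt=1+\frac1\Delta+\frac3{\Delta^2}.\qedhere
\]
\end{proof}

\section{Proof}\label{Proof}

\subsection{Orientation}\label{Orient}

This subsection is only motivation. By Lemma~\ref{euler}, $\chi$ should become infinite when the number of cycles per vertex in a large chain drops to $\Delta/q-1$. In a large, nearly critical chain one expects about $1/(2\Delta)$ squares per vertex and far fewer longer cycles. This suggests a transition at $q=\Delta-\frac12$. To prove disorder at $q=\Delta$ we only need to show that chains contain \emph{some} density of squares, and we do this in Section~\ref{Cycles}.

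For order, we show that a certain function $\Phi(m)$ is convex and vanishes at $m=1$. This gives $M\ge1-g(1-\lambda)$, which is the conclusion one would draw from the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}. Their proof reflects across the midpoints of edges, which is not available for colorings. The inequality settles $q\le\Delta-2$, but at $q=\Delta-1$ its right side is only $O(\Delta^{-3})$, of uncontrolled sign.

For this last case we prove that $\Phi$ is strictly convex, with a quantitative bound. The reason is a nonlinear feature of colorings: two neighbors of the same color forbid no more than one of them does. A diagonal mirror detects this, because it contains two opposite corners of a square.

\subsection{Cycles}\label{Cycles}

\begin{proof}[Proof of Lemma~\ref{euler}]
We may take $y$ even. Summing Lemma~\ref{kempe}(b) over all edges and using (a), we find that the expected number of edges of $K$ is $(\Delta/q)\chi$. Since $K$ is connected, its number of edges is $|K|-1+\cyc(K)$.
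\end{proof}

\begin{proof}[Proof of the second half of Theorem~\ref{cube}]
For $q>d$, Lemma~\ref{euler} gives $\chi\le q/(q-d)\le d+1$. So let $q=d$. Then $\E\cyc(K)=1$, and $\E\sq(K)\le d$ by \eqref{sqcyc}.

The chain $K$ contains at least $|K|-2$ paths with two edges. Such a path $vuz$ lies in a unique square $vuzw$. Call the path \emph{open} if no neighbor of $w$ has color $f_u$. We claim that, given $f_y$, $b$ and $K$, each path is open with probability at least $4^{-C_0}$.

This is clear if $w\in K$. Otherwise let $j$ be the number of neighbors of $w$ that lie outside $K$ and have a color in $\{f_y,b\}$. The coloring of $Q_d-K$ is a uniform list coloring, in which the neighbors of $K$ have lost the colors $f_y$ and $b$. So $\E j\le2C_0$ by Lemma~\ref{lists}. By parity, neighbors of $w$ in the same $\{f_y,b\}$-chain have the same color, and those in $K$ have color $f_v$. If we switch the other $\{f_y,b\}$-chains independently at random, the path is therefore open with probability at least $2^{-j}$. The claim follows from Jensen's inequality.

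Given an open path, recolor $w$ with $f_u$. The result is a coloring in which the square $vuzw$ lies in the chain of $y$. Each pair (coloring, square) arises in at most $4q$ ways, according to the choice of $w$ and its old color. Hence
\[
4^{-C_0}(\chi-2)\le4q\,\E\sq(K)\le4d^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}(b)]
By Lemma~\ref{align}(b) it is enough to show that $u^*=0$. Take $\mu\in\cM$ with $u_1(\mu)=u^*$. For $b\ne1$ let $I_b$ be the union of the infinite $\{1,b\}$-chains. By Lemma~\ref{align}(a), its even vertices have color 1. Let
\[
\alpha_b=\pr(0\in I_b)+\pr(e_1\in I_b),\qquad\beta_b=\sum_{v\sim0}\pr(0,v\in I_b).
\]
These are the densities of vertices and of edges of $I_b$, per even vertex of $\Z^d$. Finite chains cancel under switching, so $\alpha_b=u_1-u_b$ and
\[
\pr(0,v\in I_b)=\pr(f_0=1,\ f_v=b)-\pr(f_0=b,\ f_v=1).
\]
Summing over $b$ gives $\sum_b\alpha_b=qu^*$ and $\sum_b\beta_b=2du^*$. Thus
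\begin{equation}\label{inf}
\sum_b(\beta_b-\alpha_b)=(2d-q)u^*\le0 .
\end{equation}

Every component of the restriction of $I_b$ to a box meets the boundary of the box. So by \eqref{sqcyc}, $\beta_b-\alpha_b$ is at least $1/\Delta$ times the density of squares in $I_b$. In particular it is nonnegative.

Suppose $\alpha_b>0$. Then some edge $uv$ lies in $I_b$ with positive probability. Fix a square $uvwz$. On this event, switch finite $\{1,b\}$-chains so that every such chain containing or adjacent to $w$ or $z$ has color 1 on its even vertices. Then recolor whichever of $w,z$ is even with 1, and the other with $b$. This finite modification is a proper coloring with the square inside $I_b$. Since $\mu$ is Gibbs, $I_b$ has a positive density of squares, and so $\beta_b>\alpha_b$. This contradicts \eqref{inf}. Hence every $\alpha_b$ is zero, and $u^*=0$.
\end{proof}

\subsection{Convexity}\label{Convex}

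From here to the end of Section~\ref{Sum}, $\mu$ is as in Lemma~\ref{main}. Put
\[
\xi(k)=\frac1d\sum_i\cos k_i,\qquad
\psi_x=\sigma_x-\frac1\Delta\sum_{y\sim x}\sigma_y,\qquad
D(x)=\E\ip{\psi_x}{\psi_0}.
\]
Then $D$ is the Fourier transform of $(1-\xi)^2\,dS$. Our main object is
\begin{equation}\label{Phi}
\Phi(m)=\sum_xJ_xD(x)=\frac1{p(t)}\int(1-\xi)^2e^{-t(1-\xi)}\,dS .
\end{equation}
Integrating in $t$ gives
\begin{equation}\label{ints}
\int_0^\infty p\,\Phi\,dt=1-\lambda,\qquad\int_0^\infty t\,p\,\Phi\,dt=1-M .
\end{equation}

Let $\theta$ be the reflection in the mirror $x_1=x_2$. For $z$ with $z_1=z_2=0$, set
\[
Y_z=\sum_{n\ge1}J_n'\,\psi_{ne_1+z}.
\]
(On the cube only $n=1$ occurs.) All spins appearing in $Y_z$ lie in the closed half-space $x_1\ge x_2$. So by \eqref{RP}, the function $z\mapsto\E\ip{Y_z}{\theta Y_0}$ is positive definite. It is therefore the Fourier transform of a nonnegative measure $S_\theta$ in the variables $k_3,\dots,k_d$. Put
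\[
\hat\xi=\frac1d\sum_{i\ge3}\cos k_i .
\]

\begin{lemma}\label{convex}
For $0\le m<1$,
\[
\Phi''(m)\ge\frac{\Delta^2}2\int\frac{e^{t\hat\xi}}{I(\tau)^{d-2}}\,dS_\theta\ge0 .
\]
\end{lemma}

\begin{proof}
The $J_n$ and their derivatives decay faster than exponentially in $n$, so we may differentiate \eqref{Phi} termwise. By symmetry,
\begin{equation}\label{second}
\Phi''=d\sum_nJ_n''\sum_zJ_zD(n,z)+d(d-1)\sum_{n,l}J_n'J_l'\sum_zJ_zD(n,l,z),
\end{equation}
where $z$ runs over the remaining $d-1$ or $d-2$ coordinates. Note that $J_0'=0$ and $J_0''=J_{\pm1}''=0$.

Consider the second term. The function $D$ is even in each coordinate, and
\[
\E\ip{Y_z}{\theta Y_0}=\sum_{n,l\ge1}J_n'J_l'D(n,-l,z).
\]
So the second term is $\sum_zJ_z\E\ip{Y_z}{\theta Y_0}$ multiplied by $d(d-1)$ for the cube, or by $4d(d-1)$ for the lattice. Both factors are at least $\Delta^2/2$, and the sum is the integral in the lemma.

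The first term of \eqref{second} vanishes for the cube. For the lattice we show that it is nonnegative. Put $\tilde D(n)=\sum_zJ_zD(n,z)$. The function $z\mapsto J_z$ has a positive Fourier transform. So \eqref{RP} for the mirror $x_1=0$ shows that the matrix $(\tilde D(n+l))_{n,l\ge1}$ is positive semidefinite. As $\tilde D$ is bounded, Hamburger's theorem gives a measure $\nu\ge0$ on $[-1,1]$ with
\[
\tilde D(n)=\int r^{n-2}\,d\nu(r)\qquad(n\ge2).
\]
By continuity in $r$, it remains to show that $\sum_{n\ge2}J_n''r^n\ge0$ for $|r|<1$.

Let $s=\cos\kappa$, and let $\E_\tau$ be expectation under the law of $\kappa$ tilted by $e^{\tau s}$. Then $m=\E_\tau s$ and
\[
1+2\sum_{n\ge1}J_nr^n=\E_\tau\varphi(s),\qquad\text{where }\ \varphi(s)=\frac{1-r^2}{1-2rs+r^2}.
\]
Differentiating twice gives
\[
(\E_\tau\varphi)''=\E_\tau[\varphi\,\varpi]/(\operatorname{Var}_\tau s)^2,
\]
where $\varpi$ is the monic quadratic in $s$ that is orthogonal to $1$ and $s$. It has two roots in $(-1,1)$. Subtracting from $\varphi$ its linear interpolant at these roots does not change $\E_\tau[\varphi\varpi]$, and makes the integrand nonnegative because $\varphi$ is convex.
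\end{proof}

\subsection{The endpoint}

\begin{lemma}\label{endpoint}
$\Phi(m)\to0$ as $m\to1$.
\end{lemma}

\begin{proof}
For the cube this is clear from \eqref{Phi}, since $p\ge2^{-d}$. For the lattice, $d$ is fixed in this proof and all constants may depend on it. We will show that
\begin{equation}\label{ball}
S(\{0<|k|\le r\})=O(r^{d-2})\qquad(r\le1).
\end{equation}
This makes the integral in \eqref{Phi} $O(t^{-d/2-1})$ as $t\to\infty$. Since $p(t)$ is of order $t^{-d/2}$, the lemma follows. The monotonicity we use for \eqref{ball} is the one exploited for the Ising model by Aizenman and Duminil-Copin \cite{ADC}.

Regard $S$ as a periodic measure on $\R^d$. Let $\alpha$ be one of the vectors $e_i$ or $e_i\pm e_j$, and put $v=k\cdot\alpha/|\alpha|^2$. We claim that if $s\ge0$, and the Borel sets $A$ and $A+s\alpha$ both lie in $\{0<v<\pi\}$, then
\begin{equation}\label{mono}
\begin{aligned}
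\int_A(1-\cos v)\,dS&\le\int_{A+s\alpha}(1-\cos v)\,dS,\\
\int_A(1+\cos v)\,dS&\ge\int_{A+s\alpha}(1+\cos v)\,dS.
\end{aligned}
\end{equation}

First let $\alpha=e_1$. For a trigonometric polynomial $a$ in $k_2,\dots,k_d$, put $c_n=\int e^{inv}|a|^2\,dS$, integrating over a period. This sequence is bounded and even, and $(c_{n+l})_{n,l\ge0}$ is positive semidefinite by \eqref{RP}. So $c_n=\int_{-1}^1r^{|n|}\,d\nu(r)$ for some $\nu\ge0$. Hence on $(0,\pi)$ the $v$-marginal of $|a|^2S$ has a density that is a mixture of the kernels $(1-2r\cos v+r^2)^{-1}$. Each kernel becomes nondecreasing in $v$ when multiplied by $1-\cos v$, and nonincreasing when multiplied by $1+\cos v$. The functions $|a|^2$ are dense among nonnegative continuous periodic functions, so \eqref{mono} follows.

For $\alpha=e_1-e_2$, use the coordinates $u=(k_1+k_2)/2$ and $v=(k_1-k_2)/2$, both modulo $2\pi$. The Fourier coefficient of $S$ at $(j,n,z)$ is proportional to $G(\frac{j+n}2,\frac{j-n}2,z)$ if $j+n$ is even, and is zero otherwise. The relevant quadratic form thus splits into two blocks according to the parity of $j+n$. Each block is nonnegative by \eqref{RP} for the mirror $x_1=x_2$. The rest of the argument is the same, and the other $\alpha$ follow by symmetry.

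Now let $|k|=r\in(0,1]$. By symmetry suppose $k_1\ge k_j\ge0$ for all $j$. The vectors $e_1$ and $e_1+e_j$ ($j\ge2$) form a basis. For each of them, $v$ is of order $r$ and at most $2$ near $k$. Applying \eqref{mono} along this basis gives $\delta,C>0$ such that
\begin{equation}\label{harnack}
S(A)\le C\,S(A+h)\qquad\text{whenever }A\subseteq B(k,\delta r)\text{ and }|h|\le\delta r .
\end{equation}
Here $B(\cdot,\cdot)$ is a Euclidean ball. It follows that
\[
S(B(k,\delta r))\lesssim S(B(re_1,\delta r))\lesssim r^{-2}S(B(e_1,\delta r))\lesssim r^{d-2}.
\]
The first step applies \eqref{harnack} a bounded number of times along the sphere of radius $r$. The second is the first line of \eqref{mono} with $\alpha=e_1$. The third applies \eqref{harnack} at $e_1$, to order $r^{-d}$ disjoint translates of the ball. Summing over a geometric sequence of shells gives \eqref{ball}.
\end{proof}

Lemmas~\ref{convex} and \ref{endpoint} have two consequences that we will use. First,
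\begin{equation}\label{R}
R(t):=\frac{\Phi(m)}{1-m}\quad\text{is nonincreasing in $t$, and so}\quad R(t)\le\Phi(0)\le4 .
\end{equation}
Second, $S$ has little mass where $\xi$ is bounded away from zero.

\begin{lemma}\label{spread}
For $\eta>0$ we have $S(\{\xi\le-\eta\})\le\eta^{-7}(M+O(\Delta^{-7/2}))$.
\end{lemma}

\begin{proof}
By \eqref{Phi} and \eqref{R},
\[
\int_{k\ne0}e^{-s(1-\xi)}\,dS=\int_s^\infty(t-s)\,p\,\Phi\,dt\le4\int_s^\infty(p-p_\infty)\,dt .
\]
Taking $s=\sqrt\Delta$ and using Lemma~\ref{walk}, we get $\int_{k\ne0}e^{\sqrt\Delta\,\xi}\,dS=O(1)$. Hence
\[
\int_{\xi>0}\xi^7\,dS\le M+O(\Delta^{-7/2}).
\]
On the other hand, $\int\xi^7\,dS$ is the mean of $G$ at the end of a seven-step random walk. It is nonnegative by Lemma~\ref{kempe}(a). So $\int_{\xi<0}|\xi|^7\,dS$ satisfies the same bound.
\end{proof}

\subsection{Squares}

This is the step that captures the last color.

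\begin{lemma}\label{squares}
Fix $T\ge2$. Suppose that $q=\Delta-1$, that $d$ is large in terms of $T$, and that
\begin{equation}\label{Msmall}
M\le\frac1{100(2T)^7\Del\hspace{0pt}ta^3}.
\end{equation}
Then $\Phi''\ge1/(24\Delta)$ for all $t\le T$.
\end{lemma}

\begin{proof}
Let $w=e_1+e_2$. Both $0$ and $w$ lie on the mirror $x_1=x_2$, and both are adjacent to $e_1$. For $z$ with $z_1=z_2=0$, put
\[
V_z=\one\{f_z=f_{z+w}\}\,\sigma_z,\qquad\rho=\pr(f_0=f_w)=\E|V_0|^2 .
\]
Since $G(w)\ge0$, we have $\rho\ge1/q\ge1/\Delta$.

We first show that
\begin{equation}\label{YV}
\E\ip{Y_0}{V_0}\le-(1-o(1))\,\rho/\Delta .
\end{equation}
The quantity $\E\ip{\sigma_x}{V_0}$ equals $\lambda\rho$ for $x=e_1$ and $\rho$ for $x\in\{0,w\}$. It is nonnegative for every $x$, by Lemma~\ref{kempe}(c). So
\[
\E\ip{\psi_{e_1}}{V_0}\le\rho\Big(\frac1{\Delta-2}-\frac2\Delta\Big).
\]
As $J_1'=1$, this proves \eqref{YV} for the cube. On the lattice, the $\psi_{ne_1}$ with $n\ge2$ involve only spins at vertices $x\notin\{0,w\}$. For such $x$, Lemma~\ref{lists} gives
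\[
|\E\ip{\sigma_x}{V_0}|\le\pr(f_x=f_0=f_w)+\lambda\rho=O(\Delta^{-2}).
\]
By \eqref{small}, these terms contribute $O(T\Delta^{-3})=o(\rho/\Delta)$ in total. This proves \eqref{YV}.

Let $S_Y$, $S_V$ and $S_{YV}$ be the measures in $k_3,\dots,k_d$ whose Fourier transforms are $\E\ip{Y_z}{Y_0}$, $\E\ip{V_z}{V_0}$ and $\E\ip{Y_z}{V_0}$, respectively. The total mass of $S_V$ is $\rho$. On the span of the $Y_z$ and $V_z$, both of the forms $\E\ip X{\tilde X}$ and $\E\ip X{\theta\tilde X}$ are positive semidefinite. Also $\theta V_z=V_z$. So, for every Borel set $A$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|S_{YV}(A)|^2\le\rho\,S_Y(A)\qquad\text{and}\qquad|S_{YV}(A)|^2\le\rho\,S_\theta(A).
\end{equation}

Take $A=\{\hat\xi<-1/T\}$, on which $\xi\le-1/(2T)$. The measure $S_Y$ is the projection of
\[
\Big|\sum_{n\ge1}J_n'e^{ink_1}\Big|^2(1-\xi)^2\,S,
\]
and this is at most $5S$ by \eqref{small}. So Lemma~\ref{spread} and \eqref{Msmall} give $S_Y(A)\le\Delta^{-3}/16$. The first part of \eqref{CS} and $\rho\ge1/\Delta$ then give $|S_{YV}(A)|\le\rho/(4\Delta)$.

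The total mass of $S_{YV}$ is the left side of \eqref{YV}. Hence $|S_{YV}(A^c)|\ge\rho/(2\Delta)$, and by the second part of \eqref{CS},
\[
S_\theta(A^c)\ge\rho/(4\Delta^2)\ge1/(4\Delta^3).
\]
On $A^c$, for $t\le T$, the integrand in Lemma~\ref{convex} is at least $e^{-1}-o(1)\ge1/3$. So that lemma gives $\Phi''\ge1/(24\Delta)$.
\end{proof}

\subsection{Adding up}\label{Sum}

\begin{proof}[Proof of Lemma~\ref{main}]
By \eqref{gdef}, $\int_0^\infty(g-t)\,p\,(1-m)\,dt=0$. With \eqref{ints} this gives
\begin{equation}\label{key}
M=1-g(1-\lambda)+\int_0^\infty(g-t)\,\big(R(t)-R(g)\big)\,p\,(1-m)\,dt .
\end{equation}
The integrand is nonnegative by \eqref{R}. So $M\ge g\,(\lambda-(g-1)/g)$. By Lemma~\ref{walk}, $g\ge1$ and
\[
\frac{g-1}g=\frac1{\Delta-2}+O(\Delta^{-3}).
\]
Since $M\ge0$, this proves \eqref{first}. It also gives $M=\Omega(\Delta^{-2})$ when $q\le\Delta-2$.

Now let $q=\Delta-1$. Then $1-g(1-\lambda)\ge-C_1\Delta^{-3}$ for an absolute constant $C_1>0$. Put $T=1000(C_1+1)+1$. We show that \eqref{Msmall} is impossible, which will complete the proof.

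Suppose that it holds. We have $R'=F/(1-m)^2$, where $F=\Phi+(1-m)\Phi'$. Here $F\le0$ by \eqref{R}, and $F'=(1-m)\Phi''\ge0$. So for $t\le1$, Lemma~\ref{squares} and \eqref{small} give
\[
-R'\ge-F\ge\int_{m(1)}^{m(T)}(1-m)\,\Phi''\,dm\ge(1-o(1))\frac{T-1}{24\Delta^2}.
\]
Thus $R(1/2)-R(1)\ge(1-o(1))(T-1)/(48\Delta^3)$.

For $t\le1/2$ we have $(g-t)\,p\,(1-m)\ge1/10$ and $R(t)-R(g)\ge R(1/2)-R(1)$. Keeping only this range of the integral in \eqref{key}, we get
\[
M\ge-\frac{C_1}{\Delta^3}+\frac{T-1}{1000\Delta^3}=\frac1{\Delta^3},
\]
contrary to \eqref{Msmall}.
\end{proof}

\subsection{Mirrors in the lattice}

It remains to prove Lemma~\ref{exist}. We select a maximal measure by maximizing a second quantity. If this measure were not reflection positive, we could cut it along mirrors and glue it back so as to increase that quantity at no cost in entropy. The connection between maximal entropy and conditional independence across a hyperplane is due to Goldstein, Kuik and Schlijper \cite{GKS}.

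Let $\eta(x)$ be either $x_1$ or $x_1-x_2$. Let $\theta$ be the reflection in the mirror $\eta=0$, and put
\[
\Lambda=\{x\in\Z^d:\eta(x)=0\}\cong\Z^{d-1}.
\]
We need a strict form of the reflection positivity of power laws \cite{FILS,FL}.

\begin{claim}\label{strict}
Let $B$ be a bounded, positive semidefinite, $\Lambda$-invariant kernel on $\{x\in\Z^d:\eta(x)\ge1\}$. If
\[
\sum_{n\ge1}\ \sum_{\eta(y)\ge1}|ne_1-\theta y|^{-5d}B(ne_1,y)\le0,
\]
then $B=0$.
\end{claim}

\begin{proof}
Constants here depend on $d$. Let $\bar x\in\R^{d-1}$ be the projection of $x$ to the mirror, and $x_\perp$ the distance of $x$ from the mirror. For $x,y$ on the positive side,
\[
|x-\theta y|^{-5d}=c\int_0^\infty\!\!\int_{|\zeta|<s}(s^2-|\zeta|^2)^{2d}\,e^{-s(x_\perp+y_\perp)+i\zeta\cdot(\bar x-\bar y)}\,d\zeta\,ds
\]
with $c>0$. (With a real exponent $-st-\zeta\cdot v$, where $|v|<t$, the integral is a multiple of $(t^2-|v|^2)^{-5d/2}$, by Lorentz invariance and scaling. The formula is the analytic continuation in $v$.)

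Let $\phi$ be the Fourier transform of $(1-|\zeta|^2)_+^d$ on $\R^{d-1}$. It is real and continuous, with $\phi(0)>0$ and $|\phi(v)|\le C(1+|v|)^{-d}$. Put
\[
a_{s,z}(x)=s^{3d-1}e^{-sx_\perp}\phi(s(\bar x-z)).
\]
By Plancherel's theorem, $|x-\theta y|^{-5d}$ is a positive multiple of
\[
\int_0^\infty\!\!\int_{\R^{d-1}}a_{s,z}(x)\,a_{s,z}(y)\,dz\,ds .
\]
Also
\[
\sum_x|a_{s,z}(x)|\le Cs^{3d-1}(1+s^{1-d})/(e^{s/2}-1),
\]
which is square integrable in $s$.

Write $B(x,y)=\ip{w_x}{w_y}$ for bounded vectors $w_x$ in a Hilbert space. By $\Lambda$-invariance and Fubini's theorem, the sum in the claim is a positive multiple of
\[
\int_0^\infty\!\!\int_{\R^{d-1}/\Lambda}\Big\|\sum_xa_{s,z}(x)\,w_x\Big\|^2dz\,ds .
\]
The integrand is continuous, so it vanishes identically.

Suppose that $w$ vanishes on all layers closer to the mirror than $y$. Take $z=\bar y$, divide $\sum_xa_{s,z}(x)w_x=0$ by $s^{3d-1}e^{-sy_\perp}$, and let $s\to\infty$. This leaves $\phi(0)w_y=0$. So $w=0$, by induction on the layers.
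\end{proof}

\begin{proof}[Proof of Lemma~\ref{exist}]
For a periodic measure $\mu$, let $U(\mu)$ be the average over $x$ of
\[
\sum_{y\ne x}|x-y|^{-5d}\,\E\ip{\sigma_x}{\sigma_y}.
\]
By compactness, $U$ has a maximum on the translation-invariant maximal measures. Averaging over symmetries does not change $U$. So there is a symmetric maximal measure $\mu$ that maximizes $U$ over all maximal measures. We verify \eqref{RP} for $\mu$. By symmetry, it is enough to treat the two mirrors $\eta=0$.

\mn
\emph{Layers.}
Let $f^n$ be the coloring of the layer $ne_1+\Lambda$, regarded as a process indexed by $\Lambda$. Consider the stationary Markov chain of layers whose consecutive pairs have the law of $(f^0,f^1)$. It is a translation-invariant proper coloring with entropy $h(f^1\mid f^0)$. So $h(f^1\mid f^0)\le h^*$. But $h(f^1\mid f^0,\dots,f^{-j})$ decreases to $h^*$ as $j\to\infty$, and so it equals $h^*$ for every $j\ge0$.

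Fix $\ell\ge1$. Let $L$ and $\bar L$ be the restrictions of $f$ and $f\circ\theta$ to the slab $\{0\le\eta\le\ell\}$. They are exchangeable, and they agree on layer $0$. By the chain rule,
\begin{equation}\label{slab}
h(L\mid\bar L)=h(L\mid f^0)=\ell h^* .
\end{equation}

\mn
\emph{Regluing.}
Given $L$, let $\bar L_1,\dots,\bar L_j$ be independent samples from the conditional law of $\bar L$, and write $\bar L_*$ for this tuple. Let $L'$ be a conditionally independent copy of $L$ given $\bar L_*$. Then $L'$ agrees with $L$ on layer $0$, and by \eqref{slab},
\begin{align*}
h(L\mid L')\ge h(L\mid\bar L_*)&=h(L\mid f^0)+h(\bar L_*\mid L)-h(\bar L_*\mid f^0)\\
&\ge\ell h^*+j\ell h^*-j\ell h^*=\ell h^* .
\end{align*}

Place $L'\circ\theta$ on $\{-\ell\le\eta\le0\}$ and $L$ on $\{0\le\eta\le\ell\}$. Each of these slabs has the law given to it by $\mu$. So the pair defines a Markov chain of slabs, stationary under translation by $\ell e_1$. This is a periodic measure $\mu'$ on proper colorings, with entropy $h(L\mid L')/\ell\ge h^*$. It is therefore maximal, and
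\begin{equation}\label{UU}
U(\mu')\le U(\mu).
\end{equation}

For square integrable $\R^q$-valued functions $X,\tilde X$ of a slab, define
\[
B_\ell(X,\tilde X)=\lim_{j\to\infty}\E\ip{X(L)}{\tilde X(L')}-\E\ip{X(L)}{\tilde X(\bar L)} .
\]
The limit exists by martingale convergence, because
\begin{equation}\label{pos}
\E\ip{X(L)}{X(L')}=\E\big|\E[X(L)\mid\bar L_*]\big|^2 .
\end{equation}

Now compare $U(\mu')$ with $U(\mu)$. Pairs of vertices in a common slab contribute equally to both. Pairs separated by two or more seams contribute $O(\ell^{-4d})$, for fixed $d$. The remaining pairs are separated by exactly one seam, and there is one seam in every $\ell$ layers. So multiplying \eqref{UU} by $\ell/2$ and letting $j\to\infty$ gives
\begin{equation}\label{seam}
\sum_{n=1}^\ell\ \sum_{1\le\eta(y)\le\ell}|ne_1-\theta y|^{-5d}B_\ell(\sigma_{ne_1},\sigma_y)\le O(\ell^{1-4d}).
\end{equation}

\mn
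\emph{Positivity.}
We claim that $B_\ell$ is positive semidefinite. The operator $A$ given by $AX(L)=\E[X(\bar L)\mid L]$ is a self-adjoint contraction. Let $\Pi$ be the orthogonal projection onto the closure of its range. Then $A=\Pi A\Pi$, so
\[
\E\ip{X(L)}{X(\bar L)}\le\|\Pi X\|^2 .
\]
On the other hand, for any $\tilde X$, the average $j^{-1}\sum_i\tilde X(\bar L_i)$ is a function of $\bar L_*$ that converges in mean square to $A\tilde X(L)$. So the limit of \eqref{pos} is at least
\[
\sup_{\tilde X}\big(2\,\E\ip{X(L)}{A\tilde X(L)}-\|A\tilde X\|^2\big)=\|\Pi X\|^2 .
\]
This proves the claim. If $V$ depends only on layer $0$, then $B_\ell(V,V)=0$, and hence $B_\ell(V,\cdot)=0$.

The numbers $B_\ell(\sigma_x,\sigma_y)$ are at most $2$ in absolute value. By \eqref{seam} and dominated convergence, every subsequential limit of these kernels satisfies the hypotheses of Claim~\ref{strict}. So they tend to zero pointwise as $\ell\to\infty$. For $X$ as in \eqref{RP}, it follows that $B_\ell(X,X)\to0$. Since \eqref{pos} is nonnegative,
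\[
\E\ip X{\theta X}\ge-B_\ell(X,X)
\]
for all large $\ell$, and \eqref{RP} follows.
\end{proof}

\section{Fewer dimensions}\label{More}

Two questions about the lattice remain. First, Theorem~\ref{lattice}(b) excludes the breaking of color symmetry, but not the coexistence of several color-symmetric measures. So we have not proved uniqueness for $q\ge2d$. Second, Lemma~\ref{squares} needs $d$ to be very large, and we have made no attempt to optimize it. We expect that neither limitation is real.

\begin{conjecture}
For every $d\ge3$, the $q$-colorings of $\Z^d$ have a unique periodic Gibbs measure of maximal entropy if and only if $q\ge2d$.
\end{conjecture}

For the cube, \eqref{first} gives $\chi=\Omega(N/d^2)$ when $q\le d-2$. The heuristic in Section~\ref{Orient} suggests that this is also the right order for $q=d-1$, and that $\chi$ has order $d$ for $q=d$. If so, each bound in Theorem~\ref{cube} is a factor of order $d$ from the truth.

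\mn
\emph{Typographical correction.} Display \eqref{Msmall} should read $M\le 1/\big(100\,(2T)^7\,\Delta^3\big)$.

\end{document}
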